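\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm U}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}

\begin{document}
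\title[Geometric cycles and CM abelian varieties]{Geometric cycles, CM abelian varieties and cycles of small dimension on compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E40, 14G35, 14C30, 11F75}

\begin{abstract}
Let $X_\Gamma$ be any irreducible compact locally Hermitian symmetric space defined by a congruence subgroup. We show that if $\dim_\C X_\Gamma\ge j^2(4j+3)$, then its homology in degree $j$ comes, through algebraic correspondences, from abelian varieties with complex multiplication. No condition is placed on the type of the group, its signatures or the underlying division algebra. For the group of a form in $n$ variables the admissible range of $j$ is linear in $n$. Together with the recently proved Hodge conjecture for CM abelian varieties, this gives the Hodge and Tate conjectures for $k$-dimensional cycles on every such variety of dimension at least $4k^2(8k+3)$. It also gives the Tate conjecture for the good reductions, and the generalized Hodge conjecture, in the same range. The classes are carried by geometric cycles that are products of ball quotients.
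\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a totally real number field and let $\G$ be a simply connected, absolutely almost simple, anisotropic algebraic group over $F$. Put $G_v=\G(F_v)$ and $G=\prod_{v\mid\infty}G_v$, and let $K\subset G$ be a maximal compact subgroup. We suppose throughout that $X=G/K$ is Hermitian symmetric, of complex dimension $N>0$. We fix an invariant complex structure on $X$ and write $X_u$ for the compact dual. For a torsionless congruence subgroup $\Gamma\subset\G(F)$, the quotient $X_\Gamma=\Gamma\backslash X$ is a smooth projective variety. Each connected component of a compact Shimura variety is finitely covered by a product of such varieties.

The cohomology of $X_u$ embeds in that of $X_\Gamma$ as the space of invariant classes. Millson and Raghunathan \cite{mr} discovered that totally geodesic cycles can have classes which are not invariant. Mondal and Sankaran \cite{ms} constructed complex analytic cycles of this kind for every irreducible $X$, and in many cases identified an automorphic representation $A_\fq$ that these cycles detect. Behind such results lies the converse question: how much of the cohomology is accounted for by geometric cycles, and are the Hodge classes of $X_\Gamma$ algebraic?

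The principal results on this question are those of Bergeron, Millson and M\oe glin. They proved the Hodge conjecture for standard ball quotients of dimension $m$ outside the codimensions in $]m/3,2m/3[$ \cite{bmm}, and in a similar range for quadratic forms that are indefinite at one real place \cite{bmm2}. They also observed that special cycles fail to span the Hodge classes of a ball quotient already in codimension one. In higher rank, Venkataramana \cite{v3} proved that the Hodge classes of degree $4n-4$ are algebraic on certain quotients attached to $\SU(2,n)$, $n\ge5$. Clozel and Venkataramana \cite{cv,v1} showed that some low degree cohomology groups have abelian Mumford--Tate group. All these results concern particular families. Our aim is a theorem that applies to every $\G$.

Let $j\ge1$. We say that $\G$ is \emph{$j$-large} if at least one of the following holds.
\begin{itemize}
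\item[(a)] $N\ge j^2(4j+3)$.
\item[(b)] $\G$ is the simply connected group attached to a Hermitian or skew-Hermitian form in $n$ variables over a division algebra with involution, and $n\ge4j+3$. For a quadratic form we require $n\ge 6j+3$.
\end{itemize}

\begin{theorem}\label{main1}
Suppose that $\G$ is $j$-large. Then the generalized Hodge conjecture holds for $H^{2N-j}(X_\Gamma;\Q)$. If $j=2k$, then moreover:
\begin{enumerate}
\item[(i)] Every Hodge class in $H^{2N-2k}(X_\Gamma;\Q)$ is a rational linear combination of classes of $k$-dimensional subvarieties.
\item[(ii)] The Tate conjecture holds for $k$-dimensional cycles on every model of $X_\Gamma$ over a finitely generated subfield of $\C$.
\item[(iii)] Let $M$ be the special fibre of a smooth projective model of $X_\Gamma$ over the local ring of a number field at a finite place. Then the Tate conjecture holds for $k$-dimensional cycles on $M$.
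\end{enumerate}
\end{theorem}

In particular, for a given $k$, the Hodge conjecture for $k$-dimensional cycles holds on \emph{all} the varieties $X_\Gamma$ of dimension at least $4k^2(8k+3)$.

Theorem \ref{main1} is a consequence of a structure theorem for the whole cohomology group. Let $M$ be a smooth complex projective variety. Denote by $\cC(M)\subset H^*(M;\C)$ the span of the classes $\gamma_*\xi$, where $A$ is an abelian variety of CM type (possibly a point), $\xi\in H^*(A;\Q)$, and $\gamma$ is an algebraic cycle on $A\times M$. We say that the elements of $\cC(M)$ are \emph{of CM origin}.

\begin{theorem}\label{main2}
If $\G$ is $j$-large, then every class in $H^{2N-j}(X_\Gamma;\C)$ is of CM origin.
\end{theorem}

The proof is more precise. Modulo invariant classes, $H^{2N-j}(X_\Gamma;\C)$ is spanned by push-forwards from geometric cycles that are products of ball quotients. The classes pushed forward are polynomials in classes of degree one and K\"ahler classes.

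The cases of main interest are unitary groups that are indefinite at several real places, and unitary and orthogonal groups over non-commutative division algebras. As far as we know, no general result on the Hodge conjecture was available for them. Non-invariant classes do occur in our range: for a Hermitian form over a CM field with signatures $(p_v,q_v)$, $q_v\le p_v$, theta series provide them from degree $\sum q_v$ on \cite[Ch.~VIII]{bw}, \cite{li}. Some bound on $j$ is needed in Theorem \ref{main2}, as Shimura curves show. There are two things that we do not prove. We do not construct cycles of small \emph{codimension} (but see Remark \ref{codim}). And if $X$ has a factor of type CI, DIII, EIII or EVII, then the cohomology in our range is invariant, so the classes found in \cite{ms} for those types lie beyond it.

Let us indicate the sources of the argument. The averaging of cycle classes over Hecke translates is due to Venkataramana \cite{v2}, and restriction to smaller Shimura varieties as a tool for studying Hodge structures comes from \cite{cv,v1,v3}. For ball quotients we use the surjectivity of the theta correspondence proved in \cite{bmm}, and Liu's theorem on Albanese varieties \cite{liu}. Proposition \ref{divide} adapts an argument of Clozel \cite{clozel}. The new point is that products of standard ball quotients, defined over suitable extensions of $F$, exist in every large $\G$ and carry all of its non-invariant homology of low degree.

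The automorphic results of \cite{bmm,liu,mok} rest on the stabilization of the twisted trace formula \cite{mw}. The inputs that were outstanding in this theory are supplied by the preprints \cite{agikms,hd}. To pass from Theorem \ref{main2} to Theorem \ref{main1} we use the Hodge conjecture for CM abelian varieties, proved in the preprint \cite{oai}. Theorem \ref{main2} does not depend on \cite{oai}.

The geometric cycles are constructed in \S\ref{cycles}. In \S\ref{parabolics} we list the $\theta$-stable parabolic subalgebras of small degree and restrict the corresponding classes to these cycles. The automorphic input is in \S\ref{auto}, and the theorems are proved in \S\ref{proofs}.

\medskip
\begin{center}{\bf List of notations}\end{center}
\begin{center}
\begin{tabular}{ll}
$S$ & the set of real places $v$ with $G_v$ non-compact\\
$X_v$, $X_{u,v}$ & the factors of $X$ and $X_u$ at $v\in S$\\
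$\fp=\fp_+\oplus\fp_-$ & the complexified tangent space of $X$ at the origin\\
$\cH\supset\cC\supset\cI$ & all classes, classes of CM origin, invariant classes\\
$\cS_v$, $q_v$ & the tautological bundle on $X_{u,v}$, its rank\\
$I=\coprod_{v\in S} I_v$ & an index set with $\#I_v=q_v$\\
$\fq=\fl\oplus\fu$, $R(\fq)$ & a $\theta$-stable parabolic subalgebra, $\dim\fu\cap\fp$\\
$Y_\fq$ & the compact dual of $L/(L\cap K)$\\
$\cH_\fq$, $\cP_\fq$ & the $A_\fq$-isotypic part of $\cH$, its part of degree $R(\fq)$
\end{tabular}
\end{center}

\section{Geometric cycles}\label{cycles}

\subsection{Hecke translates}
The space $\cC(M)$ is graded, is defined over $\Q$, and contains the algebraic classes. It contains $H^1(M;\C)$ if the Albanese variety of $M$ is of CM type. Classes of CM origin are preserved by pull-backs, Gysin maps and external products, and hence by cup products. So a class is of CM origin if and only if its pull-back to a finite cover is.

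Let $\cH=\varinjlim H^*(X_\Gamma;\C)$ and $\cC=\varinjlim\cC(X_\Gamma)$, the limits being over the torsionless congruence subgroups. We represent elements of $\cH$ by harmonic forms on $X$. The group $\G(F)$ acts on the algebra $\cH$, preserving $\cC$ and the normalized $L^2$ inner product.

Let $\cI\subset\cH$ be the algebra of $G$-invariant forms. By Hirzebruch proportionality we may identify $\cI$ with $H^*(X_u;\C)$ so that the Chern classes of homogeneous bundles correspond. Integration over $X_\Gamma$ then becomes a non-zero multiple of integration over $X_u$. These Chern classes generate $\cI$, so $\cI\subset\cC$.

The following is the averaging principle of \cite{v2}.

\begin{lemma}\label{average}
Let $\mathcal V\subset\cH$ be a $\G(F)$-stable subspace and let $c\in\mathcal V\cap H^*(X_\Gamma;\C)$. Then $\mathcal V$ contains the class $z\in\cI$ determined by
$\int_{X_\Gamma}z\cup w=\int_{X_\Gamma}c\cup w$ for all $w\in\cI$.
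\end{lemma}
\begin{proof}
By strong approximation, the action extends to a smooth action of $\G(\A_f)$ with the same stable subspaces. This action is unitary and admissible, hence semisimple. Its fixed vectors are the harmonic forms invariant under $\G(F)$. Since $\G(F)$ is dense in $G$, they form $\cI$. Thus $\mathcal V$ contains the orthogonal projection of $c$ to $\cI$. The Hodge star operator preserves $\cI$, so this projection is $z$.
\end{proof}

\subsection{Products of ball quotients}\label{balls}
Let $E'$ be a CM field with maximal totally real subfield $F'\ne\Q$. Let $V$ be a Hermitian space over $E'$ of dimension $m+1\ge3$, of signature $(m,1)$ at one real place and definite at the others. A \emph{standard ball quotient} is a quotient of the $m$-ball of negative lines by a torsionless congruence subgroup of $\SU(V)$.

Suppose that $\G$ is attached to a form $h$ in $n\ge7$ variables over a division algebra $D$ with involution $*$. Since $X$ is Hermitian symmetric, either $G$ has a factor locally isomorphic to $\Sp(n,\R)$ or $\SO^*(2n)$, or we are in one of two cases.
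\begin{itemize}
\item[(U)] The centre of $D$ is a CM extension $E$ of $F$, $D$ has degree $d$, and $*$ is of the second kind. Here $G_v=\SU(p_v,q_v)$ with $p_v+q_v=nd$.
\item[(O)] $h$ is a quadratic form, or a skew-Hermitian form over a quaternion algebra that splits at every real place. Here $G_v=\Spin(l,2)$ for $v\in S$, with $l=n-2$ or $l=2n-2$ respectively.
\end{itemize}
In case (U) we may assume, after modifying $*$ and $h$ without changing $\G$, that $*$ is positive at all real places and that $q_v\le p_v$ for all $v$. Then $X_{u,v}$ is the Grassmannian of $q_v$-planes in $\C^{nd}$. In case (O), $X_{u,v}$ is the quadric of isotropic lines in $\C^{l+2}$, and we put $q_v=1$ for $v\in S$. In both cases $X_v$ is an open set of negative subspaces in $X_{u,v}$. The tautological bundle $\cS_v$, of rank $q_v$, defines a bundle on $X_\Gamma$. Choose an index set $I=\coprod_{v\in S}I_v$ with $\#I_v=q_v$.

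\begin{proposition}\label{products}
Assume (U) or (O). Let $m_i\ge2$, $i\in I$, be integers. Put $n_0=\sum(m_i+1)$, or $n_0=2\sum(m_i+1)$ if $h$ is quadratic, and suppose that $n_0\le n-3$. Then there are standard ball quotients $B_i$ of dimension $m_i$, attached to Hermitian spaces $V_i$ over CM fields $E_i\supset F_i\supset F$, and a homomorphism $\prod_i\mathrm{Res}_{F_i/F}\SU(V_i)\to\G$ that induces a holomorphic map
\[f:B=\prod_{i\in I}B_i\longrightarrow X_\Gamma .\]
On universal covers, $f$ sends a family of negative lines $(\ell_i)$ to the point $(\bigoplus_{i\in I_v}\ell_i)_{v\in S}$, the sums being orthogonal.
\end{proposition}
\begin{proof}
For $i\in I_v$ we define $V_i$ and a form $h_i$ over $D$ on which $\SU(V_i)$ acts.

In case (U), use weak approximation to choose $a_i=a_i^*\in D$ with distinct eigenvalues, of signature $(d-1,1)$ at $v$ and positive at the other real places. Then $F_i=F(a_i)$ is a totally real field of degree $d$ over $F$, and $E_i=EF_i$ is a $*$-stable CM subfield of $D$. The element $a_i$ is negative at exactly one real place of $F_i$, and this place lies over $v$. Let $V_i$ be $E_i^{m_i+1}$ with the form $\langle1,\dots,1,a_i\rangle$, and let $h_i$ be the form with the same matrix on $D^{m_i+1}$.

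In case (O), put $F_i=F$ and choose $a_i\in F$ negative at $v$ only. If $h$ is quadratic, let $E_i=F(\sqrt{-1})$, define $V_i$ as before, and let $h_i$ be its trace form. If $h$ is skew-Hermitian, choose a pure quaternion $\iota$ with $\iota^2$ totally negative. Let $E_i=F(\iota)$, define $V_i$ as before, and let $h_i=\langle\iota,\dots,\iota,\iota a_i\rangle$. At a real place, Morita equivalence turns $\langle\iota\rangle$ into a definite binary quadratic form, which we normalize to be positive. In both situations we scale $h$ by an element of $F^\times$ so that its negative index is $2$ on $S$ and $0$ at the other real places.

The orthogonal sum $h_0$ of the $h_i$ has rank $n_0$. At every real place it has the same negative index as $h$. We claim that $h_0$ is a subform of $h$. Diagonalize $h_0$ and split its entries $\langle a\rangle$ off $h$ one at a time. At each step the remaining part $h'$ of $h$ has rank at least $4$. So $h'\perp\langle-a\rangle$ has rank at least $5$ and is isotropic at all finite places. It is isotropic at the real places by the comparison of signatures. By the Hasse principle \cite[Ch.~6 and Ch.~10]{scharlau} it is isotropic, and hence $h'$ represents $a$. This proves the claim.

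Since $\SU(V_i)$ is simply connected, we obtain the required homomorphism to $\G$. Each $V_i$ is anisotropic because $h$ is. As it has dimension at least $3$ and is indefinite at one place, $F_i\ne\Q$.

Let $i\in I_v$. At its indefinite place, $V_i$ gives a linear subspace of $\C^{nd}$ in case (U), and an isotropic subspace of $\C^{l+2}$ in case (O). Here we choose, among the two embeddings of $E_i$ at that place, the one that fits the complex structure of $X_v$. These subspaces are mutually orthogonal, so the stated formula defines an equivariant holomorphic map from the product of balls to $X$. It descends to any sufficiently small product of congruence subgroups.
\end{proof}

Let $x_i\in H^2(B_i)$ be the first Chern class of the dual of the tautological line bundle. It is algebraic, and $\int_{B_i}x_i^{m_i}\ne0$. By the formula for $f$, the Chern roots of $f^*\cS_v^*$ are the $x_i$ with $i\in I_v$.

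\section{$\theta$-stable parabolic subalgebras}\label{parabolics}

\subsection{The decomposition of $\cH$}
Let $\fq=\fl\oplus\fu=\bigoplus_v\fq_v$ be a $\theta$-stable parabolic subalgebra, defined by an element $\lambda$ of a compact Cartan subalgebra. Put $R=R(\fq)=\dim\fu\cap\fp$. Let $e_\fq$ span $\bigwedge^R(\fu\cap\fp)$, and let $\tau(\fq)\subset\bigwedge^R\fp$ be the irreducible $K$-module that it generates. The subvariety $Y_\fq\subset X_u$ has dimension $N-R$ and has cohomology in even degrees only.

By Matsushima's formula and the results of Vogan and Zuckerman \cite{vz} (see also \cite{bw}),
\begin{equation}\label{decomp}
\cH=\cI\oplus\bigoplus_\fq\cH_\fq,\qquad \cH_\fq\cong\cP_\fq\otimes H^*(Y_\fq;\C),
\end{equation}
where $\cP_\fq$ is the part of $\cH_\fq$ of degree $R$. The sum is over the non-trivial representations $A_\fq$. The spaces $\cP_\fq$ are $\G(F)$-stable, and their harmonic forms vanish on the orthogonal complement of $\tau(\fq)$. If $\cH_\fq\ne0$, then $R(\fq_v)>0$ for \emph{every} $v\in S$. Indeed, by strong approximation an automorphic form invariant under a non-compact $G_v$ is constant.

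\begin{lemma}\label{module}
For $\alpha\in\cP_\fq$ and $z\in\cI=H^*(X_u;\C)$, the class $\alpha\cup z$ corresponds under \eqref{decomp} to $\alpha\otimes z|_{Y_\fq}$.
\end{lemma}
\begin{proof}
The isomorphism in \eqref{decomp} evaluates a cochain on the vectors $e_\fq\wedge\xi$, where $\xi\in\bigwedge(\fl\cap\fp)$ is $(L\cap K)$-invariant \cite[\S6]{vz}. The form $z$ has weight zero for $\lambda$. So it vanishes on any wedge of vectors from $\fl\cap\fp$ and $\fu\cap\fp$ that involves $\fu\cap\fp$. Hence $(\alpha\wedge z)(e_\fq\wedge\xi)=\alpha(e_\fq)z(\xi)$.
\end{proof}

\subsection{Subalgebras of small degree}\label{small}
Table \ref{tab} gives the least positive value $r_v$ of $R(\fq_v)$, taken from \cite[\S8]{vz}, together with the absolute rank $\rho$ of $\G$. In every row,
\begin{equation}\label{dimbound}
\dim X_v\le\rho\,r_v .
\end{equation}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
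\hline
Type & Lie algebra of $G_v$ & $\dim X_v$ & $r_v$ & $\rho$\\
\hline
AIII & $\mathfrak{su}(p,q)$, $q\le p$ & $pq$ & $q$ & $p+q-1$\\
BDI & $\mathfrak{so}(l,2)$, $l\ge3$ & $l$ & $2$ & $\lfloor l/2\rfloor+1$\\
CI & $\mathfrak{sp}(n,\R)$, $n\ge3$ & $n(n+1)/2$ & $n$ & $n$\\
DIII & $\mathfrak{so}^*(2n)$, $n\ge5$ & $n(n-1)/2$ & $n-1$ & $n$\\
EIII & $\mathfrak e_{6,(-14)}$ & $16$ & $8$ & $6$\\
EVII & $\mathfrak e_{7,(-25)}$ & $27$ & $11$ & $7$\\
\hline
\end{tabular}
\medskip
\caption{The least degree of a non-trivial $A_\fq$.}\label{tab}
\end{table}

We need the first two types in more detail.

\subsubsection*{Type AIII}
Let $G_v=\SU(p,q)$, $q\le p$, and suppose that $0<R(\fq_v)<p$. Write $\lambda_v=(\lambda_1,\dots,\lambda_p;\mu_1,\dots,\mu_q)$. Then $R(\fq_v)$ is the number of pairs $(i,t)$ with $\lambda_i\ne\mu_t$. If the $\mu_t$ were not all equal, this number would be at least $p$. So they have a common value $\mu$. Let $a$ and $b$ be the numbers of $\lambda_i$ above and below $\mu$, and put $s_v=a+b$. We write $A_{a,b}$ for $A_{\fq_v}$. We have $R(\fq_v)=q s_v$, and the non-compact factor of $L_v$ is $\SU(p-s_v,q)$.

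\subsubsection*{Type BDI}
Let $G_v=\Spin(l,2)$ and suppose that $0<R(\fq_v)<l/2$. The non-compact roots are $\pm\epsilon_0\pm\epsilon_i$ with $1\le i\le l/2$, together with $\pm\epsilon_0$ if $l$ is odd. If $\epsilon_0(\lambda)\ne0$, then for each $i$ one of $\epsilon_0\pm\epsilon_i$ is non-zero on $\lambda$, and so $R(\fq_v)\ge l/2$. Hence $\epsilon_0(\lambda)=0$. Then $s_v:=R(\fq_v)$ is twice the number of $i$ with $\epsilon_i(\lambda)\ne0$, and the non-compact part of $L_v$ is locally $\SO(l-s_v,2)$.

\medskip
Say that $\fq$ is \emph{small} if we are in case (U) or (O) and $\fq_v$ satisfies the above inequalities for every $v\in S$. Put $s_i=s_v$ for $i\in I_v$. Then $R=\sum_{i\in I}s_i$, with $s_i\ge1$ in case (U) and $s_i\ge2$ in case (O). The factor of $Y_\fq$ at $v$ consists of the points of $X_{u,v}$ contained in a fixed linear subspace of codimension $s_v$. Therefore its fundamental class is
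\begin{equation}\label{classY}
[Y_\fq]=\prod_{v\in S}c_{q_v}(\cS_v^*)^{s_v}\in H^*(X_u).
\end{equation}

\begin{lemma}\label{restrict}
Let $\fq$ be small, let $\alpha\in\cP_\fq$ be defined on $X_\Gamma$, and let $f$ be as in Proposition \ref{products}. Then $f^*\alpha\in\bigotimes_{i\in I}H^{s_i}(B_i;\C)$.
\end{lemma}
\begin{proof}
It suffices to show that the pull-back of the harmonic form $\alpha$ has degree $s_i$ along $B_i$ for each $i$. As $\tau(\fq)=\bigotimes_v\tau(\fq_v)$, the form $\alpha$ has degree $q_vs_v$ along $X_v$. This settles case (O).

In case (U), fix $v$ and work at a point $Z=\bigoplus_{i\in I_v}\ell_i$, where $\fp_{v,+}=\mathrm{Hom}(Z,Z^\perp)$. We have $\tau(\fq_v)\subset\tau_+\otimes\tau_-$, where $\tau_\pm\subset\bigwedge\fp_{v,\pm}$ is generated by the top exterior power of $\fu\cap\fp_{v,\pm}$. The group $\U(Z)$ acts on $\tau_+$ by $\det^{-a}$ and on $\tau_-$ by $\det^{b}$. The holomorphic tangent space of $B_i$ maps into $\mathrm{Hom}(\ell_i,Z^\perp)$, on which the torus $\prod\U(\ell_i)$ acts by the inverse of its $i$-th coordinate. So a wedge of tangent vectors to the $B_i$, $i\in I_v$, is orthogonal to $\tau_+\otimes\tau_-$ unless it has exactly $a$ holomorphic and $b$ antiholomorphic vectors from each $B_i$.
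\end{proof}

\section{Automorphic representations of unitary groups}\label{auto}

In this section we pass from a special unitary group to the full unitary group. For arbitrarily small congruence subgroups, the locally symmetric space of the former is a connected component of an adelic quotient of the latter, since the determinant of an element of finite level is a root of unity.

\subsection{Standard ball quotients}
Let $V$, of dimension $m+1\ge3$ over $E'$, be as in \S\ref{balls}. Let $v_0$ be its indefinite place and put $H=\SU(V)$. Adeles are those of $F'$. We use two known results.

\begin{itemize}
\item[(A)] \cite[Theorem 1.1]{liu}; see \cite{mura} for $m=2$. The Albanese variety of a standard ball quotient is of CM type.
\item[(B)] \cite[Theorem 7.2]{bmm}. Let $\pi$ be an irreducible space of automorphic forms on $\U(V)$, with $\pi_{v_0}=A_{a,b}$ and trivial at the other real places. Suppose that $3(a+b)+|a-b|<2(m+1)$. Then, up to twist by a character, $\pi$ is a theta lift from $\U(W)$ for a skew-Hermitian space $W$ of dimension $a+b$ over $E'$.
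\end{itemize}
We shall need no information about the signatures of $W$. The archimedean step in the next proof is a variant of the Fock model computations of \cite{bmm}.

\begin{proposition}\label{ball}
Let $B$ be a standard ball quotient of dimension $m$ and let $2s<m$. After pull-back to a finite congruence cover, every class in $H^s(B;\C)$ is a polynomial in classes of degree one and the K\"ahler class. In particular it is of CM origin.
\end{proposition}
\begin{proof}
The last assertion follows from the first and (A). By the Lefschetz decomposition and induction on $s$, it is enough to show the following, for $a+b=s\ge1$. In the congruence tower, no non-zero primitive class of type $(a,b)$ is orthogonal to all products of $a$ holomorphic and $b$ antiholomorphic one-forms.

Suppose otherwise, and pass to the adelic quotients of $\U(V)$. The primitive classes orthogonal to all such products, on all components, form a module for $\U(V)(\A_f)$. So there is an irreducible automorphic $\pi$, with $\pi_{v_0}=A_{a,b}$ and trivial at the other real places, all of whose harmonic $(a,b)$-forms are orthogonal to these products.

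As $4s<2m$, statement (B) applies and gives $W$. Let $\omega$ be the Weil representation of $H(\A)\times\U(W)(\A)$, and $\theta_\varphi$ the theta function on $H(\A)$ attached to a vector $\varphi$. Since $\pi$ is not orthogonal to the theta functions on $\U(V)(\A)$, we find after a translation that the pairing
\[\langle\phi,\varphi\rangle=\int_{H(F')\backslash H(\A)}\overline{\phi(g)}\,\theta_\varphi(g)\,dg,\qquad\phi\in\pi,\]
is not zero. It is $H(\A)$-invariant. It is also invariant under $\U(W)(F')$ acting on $\varphi$.

Write $W=W_1\perp\dots\perp W_s$ as a sum of lines. Then $\omega|_{H(\A)}=\bigotimes\omega_t$, where $\omega_t$ is attached to $W_t$, and $\theta_{\otimes\varphi_t}=\prod\theta_{\varphi_t}$. Let $\cF=\bigotimes\cF_t$ be the corresponding Fock model at the real places. Let $\tau$ be the lowest $K$-type of $\pi_\infty$, and let $\cF_\tau\subset\cF$ and $\pi_\tau\subset\pi$ be the isotypic components for the maximal compact subgroup of $H_\infty$. As $\pi_\tau$ generates $\pi$, the pairing is non-zero on $\pi_\tau\times(\cF_\tau\otimes\omega_f)$.

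\emph{The space $\cF_\tau$.} At $v_0$ the maximal compact subgroup consists of the pairs $(k,u)\in\U(m)\times\U(1)$ with $u\det k=1$. The factor of $\cF_t$ at $v_0$ is either
\[\cF^+=\C[z_1,\dots,z_m,w]\otimes u^{-1}\]
or its conjugate $\cF^-$. Here the $z_i$ span the standard representation of $\U(m)$, and $w$ has weight $u^{-1}$. The space $\fp_+$ acts on $\cF^+$ by the products $z_iw$, and $\fp_-$ by the operators $\partial^2/\partial z_i\partial w$. Thus the span of the $z_i$ is a copy of $\fp_+$ that is annihilated by $\fp_-$. Taking the vacuum vector at the definite places, we get a $K$-map $\psi_t:\fp_\pm\to\cF_t$. For every finite vector $\varphi_t$, the map $\xi\mapsto\theta_{\psi_t(\xi)\otimes\varphi_t}$ is a holomorphic one-form $\eta_t$ in the case of $\cF^+$, and an antiholomorphic one in the case of $\cF^-$ (cf.\ \cite[Ch.~VIII]{bw}).

Suppose that $\cF^+$ occurs $r$ times and $\cF^-$ occurs $s-r$ times. By \cite{kv}, the $\U(m)$-types of the polynomials in the $z$-variables have highest weights with at most $r$ positive and at most $s-r$ negative entries. The type $\tau$ is $(1^a,0^{m-s},(-1)^b)\otimes u^{b-a}$. A translate of this weight by a non-zero multiple of $(1,\dots,1)$ has at least $m-s>s$ non-zero entries. Since $\cF_\tau\ne0$, it follows that $r=a$. It also follows that $\cF_\tau$ consists of polynomials of type $(1^a,0^{m-s},(-1)^b)$ in the $z$-variables and of weight zero in the $w$-variables. At a definite place, the $\SU(m+1)$-invariant polynomials are $\U(m+1)$-invariant, because $s\le m$.

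Let $\mathcal J\subset\cF_\tau$ be the subspace of polynomials that are harmonic for the maximal compact subgroup of $\U(V)_\infty$. By \cite{kv} it is a single copy of $\tau$, generated by the product of an $a\times a$ minor and a $b\times b$ minor in the $z$-variables at $v_0$. Thus $\mathcal J$ is the image of $\tau\subset\bigwedge^a\fp_+\otimes\bigwedge^b\fp_-$ under $\psi_1\wedge\dots\wedge\psi_s$. By \cite[\S3]{howe}, $\mathcal J$ generates $\cF_\tau$ under the Lie algebra of $\U(W)_\infty$.

\emph{The contradiction.} The harmonic forms of $\pi$ are orthogonal to all the products $\eta_1\wedge\dots\wedge\eta_s$. By Schur's lemma this says that
\[\langle\phi,\varphi_\infty\otimes\varphi_f\rangle=0\qquad(\phi\in\pi_\tau,\ \varphi_\infty\in\mathcal J,\ \varphi_f\in\omega_f).\]
By invariance under $\U(W)(F')$, the same holds with $\omega(g')\varphi_\infty$ in place of $\varphi_\infty$, for $g'$ in the image of $\U(W)(F')$ in $\U(W)_\infty$. That image is dense, so it holds for all $g'\in\U(W)_\infty$. Differentiating, we see that the pairing vanishes on $\pi_\tau\times(\cF_\tau\otimes\omega_f)$. This is a contradiction.
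\end{proof}

\subsection{Division algebras}
Proposition \ref{products} is of no use when $n$ is small and $d$ is large. In that situation we show that there is nothing to prove. For $n=1$ and $D$ satisfying a local condition, the following result is contained in \cite{clozel}.

\begin{proposition}\label{divide}
Let $\G$ be attached to a Hermitian form in $n\ge1$ variables over a division algebra $D$ of degree $d$ over a CM field $E$, with involution of the second kind. Put $\nu=nd$. Suppose that $\cH_\fq\ne0$, and that $A_{\fq_v}=A_{a,b}$ at some $v\in S$, with $s=a+b<\nu/2$. Then $d$ divides $s$.
\end{proposition}
\begin{proof}
Let $\widetilde\G$ be the full unitary group. It has an automorphic representation $\pi$ with the infinitesimal character of the trivial representation and with $\pi_v=A_{a,b}$. Since $\widetilde\G$ is anisotropic, its trace formula is the trace on $L^2(\widetilde\G(F)\backslash\widetilde\G(\A))$. Take the part of the stable trace formula \cite{arthur} that has the infinitesimal character of $\pi$ and, at almost all places, its Satake parameters; see \cite[\S3.3]{kmsw}. By the stable multiplicity formula \cite[Theorem 5.1.2]{mok}, this part is an identity
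\begin{equation}\label{stf}
\sum_{\pi'}m(\pi')\operatorname{tr}\pi'(\varphi)=\sum_{(\G',\psi')}c(\G',\psi')\prod_w\varphi_w^{\G'}(\psi'_w),\qquad\varphi=\textstyle\bigotimes\varphi_w .
\end{equation}
Here $\G'$ runs over the elliptic endoscopic groups, which are products of two quasi-split unitary groups. The factor $\varphi_w^{\G'}(\psi'_w)$ is the value of the stable character of $\psi'_w$ on the transfer of $\varphi_w$. The parameters $\psi'$ are finite in number. They all induce one parameter
\[\psi=\boxplus_i\,\sigma_i\boxtimes[n_i]\]
of $\GL_\nu$ over $E$, which is determined by the Satake parameters. The $\sigma_i$ are unitary cuspidal representations, and $[n_i]$ is the representation of $\mathrm{SL}_2$ of dimension $n_i$. By linear independence of characters, the left side of \eqref{stf} is not zero, and $\pi_v$ occurs in the local factor at $v$ of some term on the right.

The $\sigma_{i,v}$ are unitary and generic, with exponents in $\frac12\mathbb Z$, and so they are tempered. Thus $\psi_v$ and $\psi'_v$ are Adams--Johnson parameters. By \cite{amr} the stable character of $\psi'_v$ is that of Adams and Johnson. By \cite{aj} its transfer is a linear combination of representations $A_{\fq'}$ with $\fl'\cong\prod_i\mathfrak{gl}(n_i)^{\dim\sigma_i}$. The representation $A_{\fq'}$ determines the non-compact factors of $L'$. For $A_{a,b}$ there is just one, namely $\U(p_v-s,q_v)$; note that $s<\nu/2\le p_v$. Hence $n_i=\nu-s$ for some $i$. As $\nu-s>\nu/2$, this $\sigma_i$ is a character $\chi$.

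Now let $w$ be a finite place of $F$ that splits in $E$, and let $d_w$ be the local index of $D$. Then $\widetilde\G(F_w)$ is an inner form of $\GL_\nu(F_w)$, and $\G'(F_w)$ is a Levi subgroup of $\GL_\nu(F_w)$. Up to a constant, $\varphi_w^{\G'}(\psi'_w)$ is the trace, on a transfer $\varphi_w^*$ of $\varphi_w$ to $\GL_\nu(F_w)$, of a representation induced from $\GL_{\nu-s}\times\GL_s$. The inducing representation is $\chi_w\circ\det$ on the first factor. The character of such an induced representation vanishes on a regular element unless its characteristic polynomial has a factor of degree $s$. The regular orbital integrals of $\varphi_w^*$ vanish unless every irreducible factor has degree divisible by $d_w$. Since \eqref{stf} is not zero, $d_w$ divides $s$.

At all other places $D$ is split, because it has an involution of the second kind and $E$ is totally imaginary. So $d$ is the least common multiple of the $d_w$, and $d$ divides $s$.
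\end{proof}

\section{Proofs of Theorems \ref{main1} and \ref{main2}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main2}]
We know that $\cI\subset\cC$. By \eqref{decomp}, $\cH_\fq$ contributes to degree $2N-j$ only if $j=R+2e$ with $e\ge0$, where $R=R(\fq)$. Its contribution is then
\begin{equation}\label{piece}
\cP_\fq\otimes H^{2(N-R)-2e}(Y_\fq;\C).
\end{equation}
Fix such a $\fq$ with $\cP_\fq\ne0$. We must show that \eqref{piece} lies in $\cC$. Recall that $R(\fq_v)>0$ for all $v\in S$, so that $\sum_{v\in S}r_v\le R\le j$.

\smallskip
\emph{Step 1: reduction to condition} (b). Suppose that (a) holds. By \eqref{dimbound} we have $N\le\rho j$, and so $\rho\ge j(4j+3)\ge7$. The types EIII and EVII would require $j\ge8$ and $\rho\le7$, which is impossible. Hence $\G$ is classical and is not a triality form. It is not an inner form of type A, as $X$ is Hermitian symmetric. So it is attached to a form in $n$ variables.

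For a quadratic form, $n\ge2\rho\ge6j+3$. For a form over a quaternion algebra with its standard involution, $n=\rho\ge4j+3$. In the unitary case, $nd=\rho+1>j(4j+3)$. Take $v\in S$. Then $R(\fq_v)\le j<nd/2\le p_v$, so $A_{\fq_v}=A_{a,b}$ with $1\le a+b\le j$. Proposition \ref{divide} gives $d\le j$, and so $n>4j+3$. Thus (b) holds in every case.

Assume (b) from now on. A factor $\Sp(n,\R)$ or $\SO^*(2n)$ would give $R\ge n-1>j$. So we are in case (U) or (O). We have $j<p_v$ in the first case and $j<l/2$ in the second. Hence $\fq$ is small, and $R=\sum_{i\in I}s_i$.

\smallskip
\emph{Step 2: the cycles.} Let $\mathbf e=(e_i)_{i\in I}$ be any family of non-negative integers with sum $e$. Put
\[m_i=2s_i+e_i+1 .\]
In case (U) we have $s_i\ge1$, so $\sum(m_i+1)\le4R+e\le4j$. In case (O) we have $s_i\ge2$, so $\sum(m_i+1)\le3R+e\le3j$. By (b), Proposition \ref{products} applies. It gives $f:B\to X_\Gamma$. Define
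\[c_{\mathbf e}=f_*\Big(\prod_{i\in I}x_i^{s_i+1}\Big)\in H^{2(N-R)-2e}(X_\Gamma;\C).\]

We claim that $\alpha\cup c_{\mathbf e}\in\cC$ for every $\alpha\in\cP_\fq$. Suppose first that $\alpha$ is defined on $X_\Gamma$. By Lemma \ref{restrict}, $f^*\alpha$ lies in $\bigotimes H^{s_i}(B_i;\C)$. Since $2s_i<m_i$, it is of CM origin by Proposition \ref{ball}. Hence so is
\[\alpha\cup c_{\mathbf e}=f_*\Big(f^*\alpha\cup\prod x_i^{s_i+1}\Big).\]
In general $\alpha$ is defined on $X_{\Gamma'}$ for some $\Gamma'\subset\Gamma$, and we replace $B$ by $B\times_{X_\Gamma}X_{\Gamma'}$. Each component of this fibre product is finitely covered by a product of standard ball quotients, mapped to $X_{\Gamma'}$ by a $\Gamma$-translate of the same embedding. As $\cP_\fq$ is $\G(F)$-stable, the same argument applies to each component. This proves the claim.

The space
\[\mathcal V=\{c\in\cH\mid\cP_\fq\cup c\subset\cC\}\]
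is $\G(F)$-stable and contains $c_{\mathbf e}$. By Lemma \ref{average} it contains the invariant class $z_{\mathbf e}$ that pairs with $\cI$ as $c_{\mathbf e}$ does. By Lemma \ref{module},
\begin{equation}\label{inC}
\cP_\fq\otimes z_{\mathbf e}|_{Y_\fq}\subset\cC .
\end{equation}

\smallskip
\emph{Step 3: the classes $z_{\mathbf e}|_{Y_\fq}$ span.} Let $w$ be a homogeneous polynomial of degree $e$ in variables indexed by $I$, symmetric in each block $I_v$. Evaluating it on the Chern roots of the $\cS_v^*$ gives an invariant class, also denoted $w$. The restrictions of these classes span $H^{2e}(Y_\fq;\C)$. This is clear for Grassmannians. For the quadrics it holds because $2e\le j-s_v<l-s_v$, so that we are below the middle degree.

By \eqref{classY}, proportionality and the definition of $z_{\mathbf e}$, there is a constant $\kappa\ne0$, independent of $w$, such that
\begin{align*}
\int_{Y_\fq}z_{\mathbf e}\cup w
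&=\int_{X_u}z_{\mathbf e}\cup w\cup\prod_{v\in S}c_{q_v}(\cS_v^*)^{s_v}\\
&=\kappa\int_B w(x)\prod_{i\in I}x_i^{2s_i+1}.
\end{align*}
Since $\dim B_i=2s_i+1+e_i$, the last integral is the coefficient of $\prod x_i^{e_i}$ in $w$, multiplied by the non-zero number $\prod\int_{B_i}x_i^{m_i}$. So if $w|_{Y_\fq}$ is orthogonal to $z_{\mathbf e}|_{Y_\fq}$ for every $\mathbf e$, then $w$ is the zero polynomial. By Poincar\'e duality on $Y_\fq$, the classes $z_{\mathbf e}|_{Y_\fq}$ span $H^{2(N-R)-2e}(Y_\fq;\C)$.

Together with \eqref{inC}, this shows that \eqref{piece} lies in $\cC$. Finally, a class on $X_\Gamma$ that is of CM origin on a finite cover is itself of CM origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We use the following statements from \cite{oai}. The rational Hodge conjecture and the generalized Hodge conjecture hold for complex abelian varieties of CM type. In combination with \cite{milne}, the Tate conjecture holds for abelian varieties over finite fields.

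By Theorem \ref{main2} there are finitely many CM abelian varieties $A_t$ and algebraic correspondences which, with suitable Tate twists, define a surjective morphism of Hodge structures
\begin{equation}\label{onto}
\Phi:\bigoplus_tH^{i_t}(A_t;\Q)(n_t)\longrightarrow H^{2N-j}(X_\Gamma;\Q).
\end{equation}
Polarizable Hodge structures are semisimple, so $\Phi$ has a section. A sub-Hodge structure of the target therefore lifts. Its projection to each summand has, allowing for the twist, at least the same Hodge coniveau, and so is supported in the predicted codimension on $A_t$. Algebraic correspondences respect the coniveau filtration \cite{ak}. This proves the generalized Hodge conjecture for $H^{2N-j}$. In the same way a Hodge class lifts to Hodge classes on the $A_t$, which are algebraic. This proves (i).

For (ii), note that the $A_t$ are defined over $\overline\Q$. The correspondences may be replaced by algebraically equivalent ones defined over the algebraic closure of the given field. So after a finite extension of that field, $\Phi\otimes\Q_\ell$ is Galois equivariant. Its source is a semisimple Galois module, and so every Tate class lifts to Tate classes on the $A_t$. On a CM abelian variety the Tate classes are spanned by the Hodge classes \cite{pohlmann}, and hence are algebraic. Averaging over the Galois group returns us to the given field.

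For (iii), enlarge the number field so that the $A_t$ and the correspondences are defined over it, and so that the $A_t$ have good reduction. Specialization of cycles is compatible with $\ell$-adic cycle classes \cite[\S20.3]{fulton}. Hence \eqref{onto} specializes to a Frobenius equivariant surjection from the cohomology of the reductions of the $A_t$ onto $H^{2N-2k}(\overline M;\Q_\ell)$. Frobenius is semisimple on the source. So Tate classes lift, and the Tate conjecture for abelian varieties over finite fields completes the proof.
\end{proof}

\begin{remark}
A $j$-large group is $j'$-large for all $j'\le j$. By the K\"unneth formula and the transfer, Theorem \ref{main2} therefore extends to finite \'etale quotients of products of varieties attached to $j$-large groups. So does Theorem \ref{main1}, whose proof uses only \eqref{onto}. This covers every smooth compact Shimura variety whose $\Q$-simple factors are $j$-large.
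\end{remark}

\begin{remark}\label{codim}
Suppose that $\G$ is $j$-large. By the hard Lefschetz theorem, $H^j(X_\Gamma;\Q)$ is isomorphic to a Tate twist of $H^{2N-j}(X_\Gamma;\Q)$. Hence its Mumford--Tate group is a torus, and the Galois action on it is potentially abelian.

Let $j=2k$. Theorem \ref{main1}(i) shows that every Hodge class of codimension $k$ is motivated in the sense of \cite{andre}, and so is absolute Hodge. The pairing between Hodge classes of complementary degrees is perfect, so it also shows that numerical and homological equivalence agree for cycles of codimension $k$. The Hodge conjecture in codimension $k$ is now equivalent to one instance of the standard conjectures: that the $(N-2k)$-th power of a hyperplane class maps the algebraic classes of codimension $k$ onto those of dimension $k$. We have not proved this.
\end{remark}

\end{document}
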